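\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Real}{\mathbf{R}}
\newcommand{\Expec}{\mathbf{E}\,}
\newcommand{\One}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Evol}{\mathcal{E}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\Rept}{Re}
\DeclareMathOperator{\Impt}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\title{Quantum diffusion via a local law and a virial identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
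In this paper we give a short proof of a theorem of F.~Hern\'andez: for the weakly random Schr\"odinger equation on $\Real^d$, $d\geq 2$, the averaged evolution of observables follows the linear Boltzmann equation in operator norm up to diffusive times $\eps^{-2-\kappa}$. After a reduction to Gaussian potentials, we test the wavefunction against the solution of the Boltzmann equation and integrate by parts once in the potential. The error is then governed by the entries of a single resolvent. Their fluctuations are bounded by the Poincar\'e inequality, following Black, Drogin and Hern\'andez, and their mean is found from a virial identity. No diagrams, renormalization or self-consistent equations are needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The kinetic description of weak disorder}
We consider the equation
\[
i\partial_t\psi=H\psi,\qquad H=H_0+\eps V,\qquad H_0=-\tfrac12\Delta,
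\]
on $\Real^d$, where $V$ is a real, centered, stationary random field with covariance
\[
R(x)=\Expec V(x)V(0)=\int e^{iq\cdot x}\rho(q)\diff q .
\]
Observables evolve on average by the channel $\Evol_t[A]=\Expec e^{itH}Ae^{-itH}$. With $\omega(p)=|p|^2/2$, its classical counterpart is the dual linear Boltzmann equation
\begin{equation}\label{eq:boltz}
\begin{gathered}
\partial_t a=p\cdot\nabla_x a+\eps^2\mcal{Q}a,\\
\mcal{Q}a(x,p)=2\pi\int\delta(\omega(p')-\omega(p))\,\rho(p-p')\,[a(x,p')-a(x,p)]\diff p'.
\end{gathered}
\end{equation}
The two are compared through the Weyl quantization
\[
\Op^w(a)f(x)=(2\pi)^{-d}\iint e^{i(x-y)\cdot p}a(\tfrac{x+y}2,p)f(y)\diff y\diff p .
\]

H.~Spohn~\cite{Sp} justified the kinetic description for times up to a small multiple of $\eps^{-2}$, and L.~Erd\H{o}s and H.-T.~Yau~\cite{EY} for any fixed multiple. Erd\H{o}s, M.~Salmhofer and Yau~\cite{ESY1,ESY2} reached the times $\eps^{-2-\kappa}$ in dimension three. At these times the number of collisions diverges and the motion is diffusive. F.~Hern\'andez~\cite{H} reached such times in every dimension $d\geq2$, in operator norm, and for a large class of non-Gaussian potentials. All of these proofs expand the propagator to high order and estimate the resulting diagrams. Our purpose is to prove the theorem of~\cite{H} without such an expansion.

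\subsection{The main theorem}
\begin{definition}[Admissible potentials]\label{def:V}
A real, centered, stationary field $V$ is \emph{admissible} if one of the following holds.
\begin{enumerate}
\item[(a)] Its restrictions to sets at distance greater than $1$ are independent, and for all $k$, all points $x_j$ and all $|\alpha_j|\leq 20d$ we have $|\Expec\prod_{j=1}^k\partial^{\alpha_j}V(x_j)|\leq (C_Vk)^k$.
\item[(b)] It is Gaussian, and $|\partial^\beta R(x)|\leq C_V(1+|x|)^{-d-1-|\beta|}$ for $|\beta|\leq20d$.
\end{enumerate}
\end{definition}
This is the class of~\cite{H}, without the support condition imposed there on $R$ in case (b). We measure observables in the norm called $C^{2d+1}_{\eps^{-1},\eps^{-0.5}}$ in~\cite{H},
\[
\|a\|_*=\sum_{|\alpha|+|\beta|\leq 2d+1}\eps^{-3|\alpha|/2}\eps^{|\beta|/2}\|\partial_x^\alpha\partial_p^\beta a\|_\infty .
\]

\begin{theorem}\label{thm:main}
For $d\geq2$ and $0<\gamma\leq\frac12$ there is $\kappa=\kappa(d,\gamma)>0$ with the following property. Let $V$ be admissible, let $0<\eps\leq 1$, and let $a_t$ solve~\eqref{eq:boltz} with $a_0\in C^{2d+1}(\Real^{2d})$ supported in $\{|p|\geq\eps^\kappa\}$. Then for $0\leq t\leq\eps^{-2-\kappa}$,
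\begin{equation}\label{eq:main}
\|\Evol_t[\Op^w(a_0)]-\Op^w(a_t)\|_{op}\leq C\eps^{2+\kappa}\max\{t,\eps^{-1/2-\gamma}\}\,\|a_0\|_*,
\end{equation}
where $C$ depends only on $d$, $\gamma$ and $C_V$. Consequently, for every $\psi\in L^2$ the Wigner functions of $\psi$ and $e^{-itH}\psi$ satisfy
\[
\Big|\Expec\!\int a_0\,\mcal{W}_{e^{-itH}\psi}-\int a_t\,\mcal{W}_{\psi}\Big|
\leq C\eps^{2+\kappa}\max\{t,\eps^{-1/2-\gamma}\}\,\|a_0\|_*\|\psi\|^2 .
\]
\end{theorem}

For any fixed $\gamma$ this is Theorem~1.1 of~\cite{H} (we refer throughout to the arXiv version), with $\theta=\kappa$ and on the range $t\leq\eps^{-2-\kappa}$ announced there. Beyond that range the right side dominates $\|\Evol_t[\Op^w(a_0)]\|_{op}$, so the inequality no longer says anything about the Schr\"odinger equation. The normalization of the collision kernel, which is implicit in~\cite{H}, is fixed by~\eqref{eq:boltz}.

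We have made one correction. The bound is printed in~\cite{H} with $t$ in place of the maximum, and in that form it is false for short times. In Section~\ref{sec:sharp} we give an example in which the left side is at least $c\eps^2t$ at $t=\eps^{-1/2}$. Thus the exponent $\frac12$ in~\eqref{eq:main} cannot be lowered.

\subsection{An informal sketch of the proof}
Suppose that $V$ is Gaussian, and let $A_r$ be a quantization of $a_r$. We want to show that $\Expec\jb{\psi_s,A_{t-s}\psi_s}$ is almost constant in $s$. In its derivative the transport terms cancel. Gaussian integration by parts turns the contribution of the potential into
\begin{equation}\label{eq:sketch}
2\eps^2\Rept\Expec\int_0^s\big\langle\psi_s,\big(S[A_{t-s}e^{-iuH}]-A_{t-s}S[e^{-iuH}]\big)\psi_{s-u}\big\rangle\diff u,
\end{equation}
where $S$ multiplies the kernel of an operator by $R(x-y)$. This is a gain term minus a loss term, with memory. Since $R$ decays, only the amplitude for \emph{returning} to a given place after time $u$ enters. If $e^{-iuH}$ can be replaced here by a damped free propagator $e^{-u/\tau}e^{-iuH_0}$ with $\tau\ll\eps^{-1}$, then a direct computation reduces~\eqref{eq:sketch} to the operator $\eps^2\mcal{Q}$.

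By Plancherel's theorem in time, this replacement is a local law: the entries of $G(E+i\eta)=(H-E-i\eta)^{-1}$ at $\eta=\eps^{2+\kappa}$ should be close to those of the free resolvent at $E+i/\tau$. We prove it in three steps.
\begin{enumerate}
\item The noncommutative Khintchine inequality gives a factorization $G=DMD$, where $D$ is an explicit Fourier multiplier and $\|M\|\lesssim\eps^{-2\kappa}$. Up to this small loss, $G$ inherits the mapping properties of the free resolvent.
\item In particular it inherits the Stein--Tomas estimate. The Poincar\'e inequality then shows that its entries fluctuate by about $\eps^{1/2}$ at most.
\item A change of energy can be undone by a dilation of space, and a small dilation hardly changes the covariance of $V$. So the entries of $\Expec G(z)$ vary slowly with $z$, and $z$ can be moved up to height $1/\tau$, where the potential is negligible.
\end{enumerate}
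Step (1) also bounds the influence of the potential in any one unit cube. This is what allows us to replace a non-Gaussian potential by a Gaussian one.

\subsection{Related works and the sources of the ideas}
The closest work in method is that of A.~Black, R.~Drogin and Hern\'andez~\cite{BDH1,BDH2}, simplified in the notes~\cite{H2} and extended to block models by H.~Fu~\cite{Fu}. The paper~\cite{BDH2} proves diffusion without diagrams for the Gaussian Anderson model on $\mathbf{Z}^d$. Its conclusions hold with high probability and on longer time scales than ours. They concern the resolvent and time averages of the position distribution, and do not give the Boltzmann equation at a fixed time.

Steps (1) and (2) above are adapted from these papers. The square root cancellation behind step (1) goes back to W.~Schlag, C.~Shubin and T.~Wolff~\cite{SSW} and to J.~Bourgain~\cite{Bo}, and its derivation from the Khintchine inequality is due to~\cite{BDH1}. The use of the Poincar\'e inequality together with an $\ell^4$ bound on the resolvent is due to~\cite{BDH2}. The argument of~\cite{BDH2} continues with a self-consistent equation for $\Expec G$, its stability theory, and a second equation for a product of two resolvents. Here all three are replaced by the identity~\eqref{eq:sketch} and by step (3). To our knowledge this use of them is new.

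The commutator with dilations is the classical one from the virial theorem and from Mourre theory~\cite{Mo}. Ward-type identities for the averaged Green function slightly below the scale $\eps^2$ were studied by J.~Magnen, G.~Poirot and V.~Rivasseau~\cite{MPR}. Our Gaussian comparison is C.~Stein's argument for locally dependent variables~\cite{StC}, in an interpolation form like that of~\cite{Ro}. The short-memory computation in Section~\ref{sec:markov} is a version of the usual weak coupling argument~\cite{Da}. The wavepacket quantization at scale $\eps^{-1}$ is the one used in~\cite{H}. No result of~\cite{H,BDH1,BDH2,H2} is assumed below.

\section{Outline of the proof}\label{sec:outline}
In this section we fix notation, list the classical inequalities that we quote, and reduce Theorem~\ref{thm:main} to one lemma and three propositions.

\subsection{Notation and parameters}
Inner products are conjugate linear in the first slot, the Fourier transform in space is unitary, and $\jb{x}=(1+|x|^2)^{1/2}$. Unlabelled norms are $L^2$ norms or operator norms. We write $\One_n$ for the indicator of the unit cube $Q_n$ centered at $n\in\mathbf{Z}^d$, and $\One_{|p|\geq\lambda}$ for the projection onto momenta of size at least $\lambda$.

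By linearity we assume that $a_0$ is real and $\|a_0\|_*=1$. We fix $t$ and set
\begin{gather*}
N=\eps^{-\kappa},\qquad \eta=\eps^2/N,\qquad\eta_0=\eps^2N,\qquad E_0=(4N)^{-2},\\
T=\max\{t,\eps^{-1/2-\gamma}\},\qquad\mu=(\eps^{1/2}T)^{-1/5},\qquad\tau=\eps^{-1/2}/\mu .
\end{gather*}
The goal is an error $O(\eps^2T/N)$. The time $\tau$ will be the length of the memory, and $\mu$ the accuracy of the local law.

We write $X\lesssim Y$ for $X\leq CY$ with $C=C(d,\gamma,C_V)$, and $X\lessapprox Y$ for $X\lesssim N^{C_d}Y$ with an exponent depending \emph{only on $d$}. Finitely many such exponents occur. We choose $\kappa$ so small that each bound $X\lessapprox\eps^{\gamma/10}Y$ below implies $X\lesssim Y/N$. Since $T\leq1/\eta\leq\eps^{-3}$, we have
\begin{equation}\label{eq:params}
\eps^{3/10}\lessapprox\mu\leq\eps^{\gamma/5},\qquad\tau=\mu^4T\lessapprox\eps^{-4/5}.
\end{equation}

An event holds \emph{with overwhelming probability} if it fails with probability at most $C_m\eps^m$ for every $m$. By Markov's inequality, if $\Expec|Y|^m\leq C_mB^m$ for all $m$, then $|Y|\leq NB$ with overwhelming probability. Whenever we take the expectation of a quantity bounded on such an event, its second moment will trivially be at most a power of $1/\eps$, so the complementary event can be ignored.

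In both cases of Definition~\ref{def:V}, the covariance obeys the bounds in (b) with some constant, and Sobolev embedding gives
\begin{equation}\label{eq:Vmoments}
\Expec\|V\|_{C^1(Q_0)}^m\leq C_m\quad\text{for all }m.
\end{equation}
Hence $V$ and $\nabla V$ almost surely grow at most linearly, and $H$ is essentially self-adjoint on $C_c^\infty$ by the Faris--Lavine theorem~\cite[\S X.5]{RS}. Because $\jb{x}^{1/2}(1-\Delta)^{2d}R$ is integrable,
\begin{equation}\label{eq:rho}
0\leq\rho(q)\lesssim\jb{q}^{-4d},\qquad|\rho(q)-\rho(q')|\lesssim|q-q'|^{1/2}\jb{q}^{-4d}\quad\text{if }|q-q'|\leq1 .
\end{equation}
Finally, uniformly in $E$,
\begin{equation}\label{eq:shell}
\int\delta(\omega(p')-E)\jb{p-p'}^{-2d}\diff p'\lesssim\jb{p}^{-1}.
\end{equation}
Indeed, with $\lambda=\sqrt{2E}$ the integral is always $O(\lambda^{-1})$, and it is $O(\lambda^{d-2}\jb{p}^{-2d})$ if $\lambda\leq\jb{p}/4$.

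\subsection{Five classical inequalities}\label{sec:tools}
\begin{itemize}
\item \emph{Noncommutative Khintchine}~\cite{LP}. If the $X_j$ are self-adjoint and the $\sigma_j$ are independent signs or standard Gaussians, then $\Expec\trace(\sum\sigma_jX_j)^{2m}\leq C_m\trace(\sum X_j^2)^m$ for integers $m\geq1$.
\item \emph{Kato--Seiler--Simon}~\cite[Theorem 4.1]{Si}. For $2\leq r<\infty$, the Schatten $r$-norm of $f(x)g(-i\nabla)$ is at most $\|f\|_{L^r}\|g\|_{L^r}$.
\item \emph{Stein--Tomas}~\cite[Chapter IX]{StE}. For $d\geq 2$ and $q=\frac{2(d+1)}{d-1}$, we have $\|\widehat f\|_{L^2(\mathbf{S}^{d-1})}\leq C\|f\|_{L^{q'}}$.
\item \emph{Gaussian Poincar\'e}~\cite[Chapter 2]{Pi}. Let $W$ be a centered Gaussian vector in a separable Banach space, and let $W'$ be an independent copy, with expectation $\mathbf{E}'$. If $\Phi$ is a $C^1$ function with bounded derivative, then for $m\geq2$
\[
\Expec|\Phi(W)-\Expec\Phi(W)|^m\leq C_m\Expec\big(\mathbf{E}'|\Phi'(W)[W']|^2\big)^{m/2}.
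\]
\item \emph{Calder\'on--Vaillancourt}~\cite[\S14.5]{Gr}. We have $\|\Op^w(a)\|\leq C\max_{|\alpha|\leq2d+1}\|\partial^\alpha a\|_\infty$. By unitary rescaling, the derivatives may be taken in the variables $(\eps x,p/\eps)$.
\end{itemize}

\subsection{The test operators}
Fix a real even function $\varphi$ with $\|\varphi\|=1$ and $\widehat\varphi\in C_c^\infty(B_1)$. Define
\[
\varphi_{x,p}(y)=\eps^{d/2}\varphi(\eps(y-x))e^{ip\cdot y},\qquad\mcal{T}f(x,p)=(2\pi)^{-d/2}\jb{\varphi_{x,p},f},\qquad\Op(b)=\mcal{T}^*b\,\mcal{T}.
\]
Plancherel's theorem gives $\|\mcal{T}f(\cdot,p)\|^2=\eps^{-d}\int|\widehat\varphi(\frac{k-p}\eps)|^2|\widehat f(k)|^2\diff k$. Thus $\mcal{T}$ is an isometry, and for any multiplier $m$,
\begin{equation}\label{eq:Tmult}
\|\mcal{T}[m(-i\nabla)f](\cdot,p)\|\leq\sup_{|k-p|\leq\eps}|m(k)|\;\|\mcal{T}f(\cdot,p)\| .
\end{equation}
It follows that $\|\Op(b)\|\leq\|b\|_\infty$ and that $\Op(b)$ changes momenta by at most $2\eps$. Also $\Op(b)^*=\Op(\bar b)$, and
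\begin{equation}\label{eq:boost}
e^{iq\cdot x}\Op(b)e^{-iq\cdot x}=\Op(b(x,p-q)).
\end{equation}
The next lemma is deterministic and is proved in Appendix~\ref{sec:quant}.

\begin{lemma}\label{lem:A}
There are self-adjoint operators $A_r=\Op(b_r)$, $0\leq r\leq t$, such that:
\begin{enumerate}
\item[(i)] $\|A_r-\Op^w(a_r)\|\lessapprox\eps^2$, $\|b_r\|_\infty\lesssim1$, and $\|b_r-a_r\|_\infty\lessapprox\eps^{1/2}$.
\item[(ii)] $\|e^{iq\cdot x}A_re^{-iq\cdot x}-A_r\|\lesssim|q|/\eps$.
\item[(iii)] The operator $\dot A_r:=\partial_rA_r-i[H_0,A_r]$ satisfies $\|\dot A_r-\eps^2\Op(\mcal{Q}a_r)\|\lessapprox\eps^{5/2}$ and $\|\dot A_r\|\lesssim\eps^2$.
\item[(iv)] $A_rf(x)=(2\pi)^{-d/2}\int c_r(x,k)e^{ik\cdot x}\widehat f(k)\diff k$, where $c_r$ vanishes for $\omega(k)\leq2E_0$ and
\[
|\nabla_k^j\partial_r^lc_r|\lessapprox\eps^{-j/2}(\eps^{3/2}\jb{k})^l,\qquad j,l\in\{0,1\}.
\]
The functions $c_r$ and $\partial_rc_r$ are Lipschitz in $(x,r)$ with constant $\lessapprox\jb{k}^2$.
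\end{enumerate}
\end{lemma}
Part (i) holds for all $\eps\leq1$ and proves the theorem when $\eps$ is bounded below. Everywhere else, including in part (iv), we assume that $\eps$ is small.

\subsection{The three main propositions}
Fix $\chi_0\in C_c^\infty(B_2)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $B_1$. Let
\[
L=\eps^{-15},\qquad\chi(x)=\chi_0(x/L),\qquad W=\chi V .
\]
For a unit vector $\psi$ and a bounded real potential $w$, put
\[
F(w)=\jb{e^{-it(H_0+\eps w)}\psi,\,A_0\,e^{-it(H_0+\eps w)}\psi}.
\]

\begin{proposition}\label{prp:compare}
If $V$ is of type (a) and $V^g$ is the centered Gaussian field with the same covariance, then $|\Expec F(\chi V)-\Expec F(\chi V^g)|\lessapprox\eps^3T$.
\end{proposition}

\begin{proposition}\label{prp:gauss}
If $V$ is of type (b) and the unit vector $\psi\in H^1$ is supported in $B_L$, then
\begin{equation}\label{eq:local}
|\Expec F(W)-\jb{\psi,A_t\psi}|\lesssim\eps^2T/N+\eps^{10}\|\psi\|_{H^1}.
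\end{equation}
\end{proposition}

\begin{proposition}\label{prp:cutoff}
Let $V$ be admissible. If~\eqref{eq:local} holds for all such $\psi$ and for all spatial translates of $a_0$, then $\|\Evol_t[A_0]-A_t\|\lesssim\eps^2T/N$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $V^g$ is of type (b). So the first two propositions give~\eqref{eq:local} for every admissible $V$, and the third applies. By Lemma~\ref{lem:A}(i), and since $\Evol_t$ is a contraction, replacing $A_0$ and $A_t$ by $\Op^w(a_0)$ and $\Op^w(a_t)$ costs $\lessapprox\eps^2\leq\eps^{5/2}T$. This proves~\eqref{eq:main}. The last assertion follows from $\int a\,\mcal{W}_\psi=\jb{\psi,\Op^w(a)\psi}$.
\end{proof}

Section~\ref{sec:factor} contains the factorization of the resolvent. Proposition~\ref{prp:compare} is proved in Section~\ref{sec:compare}, Proposition~\ref{prp:gauss} in Sections~\ref{sec:law}--\ref{sec:markov}, and Proposition~\ref{prp:cutoff} in Section~\ref{sec:cutoff}. Until Section~\ref{sec:cutoff} we work only with the truncated potential, and write
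\[
U(s)=e^{-is(H_0+\eps W)},\qquad\psi_s=U(s)\psi,\qquad G(z)=(H_0+\eps W-z)^{-1}.
\]
The free propagator and resolvent are $U_0(s)$ and $G_0(z)$.

\section{A factorization of the resolvent}\label{sec:factor}
Let $D_E=|H_0-E-i\eta_0|^{-1/2}$ and $\nu=1/(2d+2)$.

\subsection{Two deterministic bounds}
\begin{lemma}\label{lem:D}
For all $n$, all $E\in\Real$ and all $\lambda\geq1$,
\begin{equation}\label{eq:Dloc}
\|\One_nD_E\|^2\lesssim|\log\eps|\jb{E}^{-\nu},\qquad\|\One_n\One_{|p|\geq\lambda}D_E\|^2\lesssim|\log\eps|\lambda^{-2\nu}.
\end{equation}
If $|E|\geq E_0$, then also
\begin{equation}\label{eq:Dfour}
\sum_n\|\One_nD_Eh\|^4\lessapprox\eps^{-1}\|h\|^4 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma_f(u)=\int\delta(\omega(k)-u)|\widehat f(k)|^2\diff k$, so that
\[
\|D_Ef\|^2=\int_0^\infty\frac{\sigma_f(u)\diff u}{|u-E-i\eta_0|}.
\]
The rescaled Stein--Tomas inequality reads $\sigma_f(u)\lesssim u^{-2\nu}\|f\|_{L^{q'}}^2$. Trivially $\sigma_f(u)\lesssim\|f\|_{L^1}^2$ for $u\leq1$. So $\sigma_f(u)\lesssim\jb{u}^{-2\nu}\|f\|^2$ if $f$ is supported in $Q_n$. Integrating over $u\geq0$, or over $u\geq\lambda^2/2$, gives~\eqref{eq:Dloc} for the adjoints.

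If $|E|\geq E_0$ then $\int_0^\infty u^{-2\nu}|u-E-i\eta_0|^{-1}\diff u\lessapprox1$, and by duality $\|D_Eh\|_{L^q}\lessapprox\|h\|$. Since $2\leq q\leq6$,
\[
\sum_n\|\One_nD_Eh\|^4\leq\Big(\sum_n\|\One_nD_Eh\|^2\Big)^{1/2}\Big(\sum_n\|\One_nD_Eh\|^6\Big)^{1/2}\leq\|D_Eh\|\,\|D_Eh\|_{L^q}^3 .
\]
Now~\eqref{eq:Dfour} follows from $\|D_E\|\leq\eta_0^{-1/2}\leq\eps^{-1}$.
\end{proof}

For a function $K$ and a bounded operator $X$, define
\[
S_K[X]=(2\pi)^{-d/2}\int\widehat K(q)\,e^{iq\cdot x}Xe^{-iq\cdot x}\diff q .
\]
This operator has kernel $K(x-y)X(x,y)$. We write $S=S_R$. For an independent copy $W'$ of $W$ we then have $\mathbf{E}'\,W'XW'=\chi S[X]\chi$.

\begin{lemma}\label{lem:S}
If $|\partial^\beta K|\lesssim\jb{x}^{-d-1}$ for $|\beta|\leq d+1$, then $\|S_K[X]\|\lesssim\sup_{m,n}\|\One_mX\One_n\|$. The same holds for operators on functions with values in a Hilbert space.
\end{lemma}
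\begin{proof}
Let $K_j$ be $K$ times a fixed smooth cutoff translated by $j$, equal to $1$ near $j+[-1,1]^d$. Then $\One_mS_K[X]\One_n=S_{K_{m-n}}[\One_mX\One_n]$ and $\|\widehat{K_j}\|_{L^1}\lesssim\jb{j}^{-d-1}$. Apply the Schur test to these blocks.
\end{proof}

\subsection{The good event}
\begin{proposition}\label{prp:factor}
With overwhelming probability $\|W\|_\infty\leq N$ and, for all $z$ with $\Impt z\geq\eta$,
\begin{equation}\label{eq:factor}
G(z)=D_EM(z)D_E,\qquad\|M(z)\|\leq10N^2,\qquad E=\Rept z .
\end{equation}
The free resolvent also has such a factorization.
\end{proposition}
We call this the \emph{good event}.

\begin{proof}
Let $\Lambda$ be the union of the $O(L^d)$ unit cubes that meet $B_{2L}$. By~\eqref{eq:Vmoments}, $\Expec\|W\|_\infty^m\leq C_mL^d$ for all $m$, which gives the first claim. We next show that with overwhelming probability
\begin{equation}\label{eq:DWD}
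\sup_{E\in\Real}\|\eps D_EWD_E\|\leq\tfrac12 .
\end{equation}

Fix $E$ and write $D=D_E$. In case (b), expand $W=\sum\sigma_jw_j$ in a Karhunen--Lo\`eve series and let $X_j=Dw_jD$. By Lemmas~\ref{lem:D} and~\ref{lem:S},
\[
\sum X_j^2=D\chi S[D^2]\chi D\leq C|\log\eps|\,D\One_\Lambda D .
\]
In case (a), let $X_n=D\One_nWD$ and split the indices $n$ into their $3^d$ classes modulo $3$. Within a class the $X_n$ are independent and centered, so by symmetrization we may insert independent signs and then condition on $W$. Here
\[
\sum X_n^2\leq\sum_{Q_n\subset\Lambda}\|W\|_\infty^2\|\One_nD\|^2\,D\One_nD\leq C|\log\eps|\,\|W\|_\infty^2\,D\One_\Lambda D .
\]
For $m>d$ the Kato--Seiler--Simon inequality gives $\trace(D\One_\Lambda D)^m\leq C_mL^d\jb{E}^d\eta_0^{-m}$. In both cases the Khintchine inequality therefore yields
\[
\Expec\|\eps DWD\|^{2m}\leq C_mL^{2d}\jb{E}^d\big(|\log\eps|/N\big)^m .
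\]
So with overwhelming probability $\|\eps D_EWD_E\|\leq\frac14$ for all $E\in\eta_0\mathbf{Z}$ with $|E|\leq L^{d/\nu}$. Since $\|D_ED_{E'}^{-1}\|^2\leq2$ when $|E-E'|\leq\eta_0$, this proves~\eqref{eq:DWD} for $|E|\leq L^{d/\nu}$. For larger $|E|$ we use~\eqref{eq:Dloc} directly:
\[
\|\eps DWD\|\leq\eps N\sum_{Q_n\subset\Lambda}\|\One_nD\|^2\lesssim\eps N|\log\eps| .
\]

The rest of the argument is deterministic, and applies also to $W=0$. If $\Impt z\geq\eta_0$, then $G_0(z)=DJD$ with $\|J\|\leq1$. The resolvent identity and~\eqref{eq:DWD} give~\eqref{eq:factor} with $M=J(1+\eps DWDJ)^{-1}$, whose norm is at most $2$. If $\eta\leq\Impt z<\eta_0$, put $z_0=E+i\eta_0$ and use
\[
G(z)=G(z_0)+(z-z_0)\,G(z_0)\big[1+(z-z_0)G(z)\big]G(z_0).
\]
Since $|z-z_0|\,\|D\|^2\leq1$, we get $\|M(z)\|\leq2+4(1+\eta_0/\eta)\leq10N^2$.
\end{proof}

\subsection{From energies to times}
Let $\mcal{H}=L^2(\Real;L^2(\Real^d))$, with the Fourier transform in time $\widetilde f(E)=\int e^{isE}f_s\diff s$. A bounded family of operators $X(E)$ acts on $\mcal{H}$ as a multiplier, with norm at most $\sup_E\|X(E)\|$. We write $\mcal{D}$, $\mcal{G}$ and $\mcal{G}_\tau$ for the multipliers $D_E$, $G(E+i\eta)$ and $G_0(E+i\eta+i/\tau)$. Explicitly,
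\begin{equation}\label{eq:retarded}
(\mcal{G}f)_s=i\int_0^\infty e^{-\eta u}U(u)f_{s-u}\diff u,\qquad
(\mcal{G}_\tau f)_s=i\int_0^\infty e^{-\eta u-u/\tau}U_0(u)f_{s-u}\diff u .
\end{equation}

\section{Reduction to a Gaussian potential}\label{sec:compare}
In this section we prove Proposition~\ref{prp:compare}. By Duhamel's formula $F$ is a smooth function on real $L^\infty$, with $\|F^{(k)}\|\lesssim(2\eps t)^k$. For perturbations in a single cube there is a much better bound. Let $Q_n^*$ be the cube of side $9$ centered at $n$.

\begin{lemma}\label{lem:influence}
On the good event there are numbers $m_n\geq0$ with $\sum_nm_n\lesssim t$ such that
\[
|F'''(W+w)[w_1,w_2,w_3]|\lessapprox\eps^3m_n\|w_1\|_\infty\|w_2\|_\infty\|w_3\|_\infty
\]
whenever $w,w_1,w_2,w_3$ are real and supported in $Q_n^*$, and $\|w\|_\infty\leq N$.
\end{lemma}
\begin{proof}
Write $B=Q_n^*$ and work in $L^2([0,t];L^2)$. Let $(\mcal{R}f)_s=i\int_0^sU(s-s')f_{s'}\diff s'$. This is $e^{\eta s}\mcal{G}e^{-\eta s}$ restricted to $[0,t]$, and $\eta t\leq1$. So~\eqref{eq:Dloc} and~\eqref{eq:factor} give $\|\One_B\mcal{R}\One_B\|\leq K$ for some $1\leq K\lessapprox1$. For $f$ supported in $B$, expanding the square gives
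\begin{equation}\label{eq:TT}
\|(\mcal{R}f)_t\|^2=2\Impt\jb{f,\mcal{R}f}\leq2K\|f\|^2 .
\end{equation}
With the potential $W+w$, the solution at time $t$ is $\psi_t+(\mcal{R}f)_t$, where
\[
f=\sum_{k\geq1}(-\eps)^kw(\mcal{R}w)^{k-1}\psi_{\bullet}
\]
and $\psi_\bullet$ denotes the function $s\mapsto\psi_s$. Setting $\phi_s=U(s-t)A_0\psi_t$, we obtain
\[
F(W+w)=F(W)-2\Impt\int_0^t\jb{\phi_s,f_s}\diff s+\jb{(\mcal{R}f)_t,A_0(\mcal{R}f)_t}.
\]
Let $m_n=\int_0^t(\|\One_B\psi_s\|^2+\|\One_B\phi_s\|^2)\diff s$. Then $\sum m_n\lesssim t$ by unitarity. By~\eqref{eq:TT}, the part of degree $k\geq1$ in $w$ comes from a $k$-linear form on $L^\infty(B)$ of norm $O(k(\eps K)^km_n)$. Since $\eps KN\leq\frac12$, we may differentiate the series three times, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:compare}]
Take $V^g$ independent of $V$, and for $0\leq\vartheta\leq\pi/2$ set
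\[
W=\chi(V\cos\vartheta+V^g\sin\vartheta),\qquad\dot W=\partial_\vartheta W .
\]
The pair $(W,\dot W)$ is centered and has range of dependence $1$. Moreover $\Expec\dot W(x)W(y)=0$ for all $x,y$. Proposition~\ref{prp:factor} holds for this $W$ uniformly in $\vartheta$, because in case (a) its proof used only centering, the range of dependence, and~\eqref{eq:Vmoments}. We have
\[
\partial_\vartheta\Expec F(W)=\sum_n\Expec F'(W)[\One_n\dot W].
\]

Fix $n$ and let $v_0=\One_n\dot W$. Split $W=v_1+v_2+v_3$ into its restrictions to the cube of side $5$ centered at $n$, to the rest of $Q_n^*$, and to the complement of $Q_n^*$. Two applications of Taylor's formula give
\[
F'(W)[v_0]=F'(v_2+v_3)[v_0]+F''(v_3)[v_0,v_1]+r_n .
\]
Here $r_n$ is an integral of terms $F'''(W+w)[v_0,v_1,v_j]$, with $j\in\{1,2\}$, $w$ supported in $Q_n^*$, and $|w|\leq|W|$.

The first term has mean zero, because $v_0$ is centered and independent of $v_2+v_3$. So does the second, because $(v_0,v_1)$ is independent of $v_3$ and $\Expec v_0(x)v_1(y)=0$. (To reduce the bilinear form to a finite sum, approximate $v_0$ and $v_1$ uniformly by step functions.) By Lemma~\ref{lem:influence} and~\eqref{eq:Vmoments}, $\sum_n|r_n|\lessapprox\eps^3t$ with overwhelming probability. Hence $|\partial_\vartheta\Expec F(W)|\lessapprox\eps^3T$, and we integrate in $\vartheta$.
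\end{proof}

\section{The local law}\label{sec:law}
In Sections~\ref{sec:law}--\ref{sec:markov} the potential is Gaussian. Set
\[
X(E)=G(E+i\eta)-G_0(E+i\eta+i/\tau),\qquad P=N^{4/\nu},\qquad\Pi=\chi_0(-i\nabla/P).
\]
Note that $P\lessapprox1$.

\begin{proposition}\label{prp:law}
Let $c(k)$ be deterministic, with $|c|\leq1$ and $|\nabla c|\leq\eps^{-1/2}$ on $\{|k|\leq2P\}$, and let $|x|,|y|\leq2L$. Suppose that $|E|\geq E_0$, or that $c$ vanishes on $\{\omega\leq2E_0\}$. Then with overwhelming probability
\[
\big|\big(c(-i\nabla)\Pi X(E)\Pi\big)(x,y)\big|\lessapprox\mu\jb{x-y}.
\]
\end{proposition}
\begin{proof}
The kernel equals $\jb{f,X(E)g}$, where
\[
\widehat f(k)=(2\pi)^{-d/2}\,\overline{c(k)}\,\chi_0(k/P)e^{-ik\cdot x},\qquad\widehat g(k)=(2\pi)^{-d/2}\chi_0(k/P)e^{-ik\cdot y}.
\]
Write $D=D_E$, $z_1=E+i\eta$ and $z_2=z_1+i/\tau$. In polar coordinates we see that
\begin{equation}\label{eq:Dh}
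\|Dh\|\lessapprox\jb{E}^{-1/2}\|\widehat h\|_\infty\quad\text{if $\widehat h$ is supported in }\{|k|\leq2P\}.
\end{equation}
So on the good event, for $z$ between $z_1$ and $z_2$, the vectors $G(z)^*f$ and $G(z)g$ have the form $Dh$ with $\|h\|\lessapprox1$. In particular their norms are $\lessapprox\eps^{-1}$. In the first three steps we assume that $|E|\geq E_0$.

\emph{Step 1: fluctuations.} The derivative of $\jb{f,Gg}$ in the direction $W'$ is $-\eps\jb{G^*f,W'Gg}$. By the decay of $R$ and by~\eqref{eq:Dfour}, on the good event
\[
\eps^2\,\mathbf{E}'|\jb{G^*f,W'Gg}|^2\lesssim\eps^2\sum_n\|\One_nG^*f\|^2\|\One_nGg\|^2\lessapprox\eps .
\]
The Poincar\'e inequality now shows that with overwhelming probability
\[
|\jb{f,G(z_1)g}-\Expec\jb{f,G(z_1)g}|\lessapprox\eps^{1/2}\lessapprox\mu .
\]

\emph{Step 2: the virial identity.} Let $Z=(\cdot-y)\cdot\nabla+d/2$ be the skew-adjoint generator of dilations about $y$. Then $[Z,H_0]=-2H_0$ and $[Z,W]=(\cdot-y)\cdot\nabla W$. Put $W^\sharp=2W+(\cdot-y)\cdot\nabla W$. Differentiating the dilated resolvent, which is legitimate since $W\in C_c^1$, gives
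\[
[Z,G]=G(2H_0-\eps[Z,W])G=2G+2zG^2-\eps GW^\sharp G .
\]
Since $\partial_zG=G^2$, this means that
\begin{equation}\label{eq:virial}
2z\,\partial_z\jb{f,Gg}=-\jb{Zf,Gg}-\jb{f,GZg}-2\jb{f,Gg}+\eps\jb{f,GW^\sharp Gg}.
\end{equation}
With the origin placed at $y$, the operator $Z$ acts on Fourier transforms as $-k\cdot\nabla_k-d/2$. Thus $\|\widehat{Zg}\|_\infty\lessapprox1$ and $\|\widehat{Zf}\|_\infty\lessapprox\eps^{-1/2}+|x-y|$. By~\eqref{eq:factor} and~\eqref{eq:Dh}, the first three terms on the right of~\eqref{eq:virial} are $\lessapprox\eps^{-1/2}\jb{x-y}$ on the good event.

In the last term we use Gaussian integration by parts:
\[
\eps\,\Expec\jb{f,GW^\sharp Gg}=-\eps^2\,\Expec\jb{G^*f,\Sigma\,Gg},\qquad\Sigma=\mathbf{E}'\big[W'G(W')^\sharp+(W')^\sharp GW'\big].
\]
Computing the covariance, we find
\[
\Sigma=\chi^\sharp S[G]\chi+\chi S[G]\chi^\sharp+\chi S_{K}[G]\chi,
\]
where $\chi^\sharp=2\chi+(\cdot-y)\cdot\nabla\chi$ and $K(v)=v\cdot\nabla R(v)$. The function $\chi^\sharp$ is bounded because $|y|\leq2L$, and $K$ satisfies the hypothesis of Lemma~\ref{lem:S}. So~\eqref{eq:Dloc} and~\eqref{eq:factor} give $\|\Sigma\|\lessapprox1$ on the good event. The expectation of the last term in~\eqref{eq:virial} is therefore $\lessapprox\eps^2\eps^{-1}\eps^{-1}=1$.

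We take the expectation of~\eqref{eq:virial}, divide by $2z$, and integrate from $z_1$ to $z_2$. As $|z|\geq E_0$, the result is
\[
|\Expec\jb{f,(G(z_1)-G(z_2))g}|\lessapprox\tau^{-1}\eps^{-1/2}\jb{x-y}=\mu\jb{x-y}.
\]

\emph{Step 3: removing the potential.} At $z_2$ we have $\|G\|\leq\tau$, and $\|G_0h\|^2\leq\tau\|Dh\|^2$ for any $h$. The same is true of $G_0^*$. Since $\Expec W=0$, the resolvent identity and~\eqref{eq:params} give
\[
|\Expec\jb{f,(G-G_0)g}|=\eps^2|\Expec\jb{WG_0^*f,GWG_0g}|\leq\eps^2\tau R(0)\|G_0^*f\|\|G_0g\|\lessapprox\eps^2\tau^2\lessapprox\mu .
\]
This completes the proof for $|E|\geq E_0$.

\emph{Step 4: small energies.} Suppose that $|E|<E_0$ and that $c$ vanishes on $\{\omega\leq2E_0\}$. Then $\omega-E\geq E_0$ on the support of $\widehat f$. Hence $|\jb{f,(G_0(z_1)-G_0(z_2))g}|\lessapprox\tau^{-1}\leq\mu$, and the deterministic vector $h=G_0(z_1)^*f$ has norm $\lessapprox1$. On the good event
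\[
|\jb{f,(G(z_1)-G_0(z_1))g}|=\eps|\jb{DWh,M(z_1)Dg}|\lessapprox\eps\|DWh\| .
\]
Finally, $DWh$ is a Gaussian vector with $\Expec\|DWh\|^2=\jb{\chi h,S[D^2]\chi h}\lessapprox1$. All moments of its norm are comparable, so $\|DWh\|\lessapprox1$ with overwhelming probability.
\end{proof}

\begin{corollary}\label{cor:law}
With overwhelming probability, for all $|x|,|y|\leq2L$, $r\in[0,t]$ and $E\in\Real$,
\begin{align}
|\partial_r^l(A_r\Pi X(E)\Pi)(x,y)|&\lessapprox\eps^{3l/2}\mu\jb{x-y},\qquad l=0,1,\label{eq:lawgain}\\
|(\Pi X(E)\Pi)(x,y)|&\lessapprox\mu\jb{x-y}+\One_{|E|<E_0}.\label{eq:lawloss}
\end{align}
\end{corollary}
\begin{proof}
These are the kernels of Proposition~\ref{prp:law} with $c=\partial_r^lc_r(x,\cdot)$, normalized using Lemma~\ref{lem:A}(iv), and with $c=1$. On the good event~\eqref{eq:Dh} gives $|\jb{f,X(E)g}|\lessapprox\jb{E}^{-1}$. This proves both bounds for $|E|\geq\eps^{-1}$, and~\eqref{eq:lawloss} for $|E|<E_0$. The remaining parameters $(x,y,r,E)$ range over a set of diameter $\eps^{-C}$. On it the kernels are Lipschitz with deterministic constant $\eps^{-C}$, by Lemma~\ref{lem:A}(iv) and the bound $\|G\|\leq1/\eta$. We conclude by a union bound over a net of polynomial size.
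\end{proof}

\section{Shortening the memory}\label{sec:memory}

\subsection{An exact identity}
Let $\mcal{A}$ be the operator on $\mcal{H}$ that acts at time $s\in[0,t]$ by $\mcal{A}(s)=A_{t-s}$. We extend it continuously to all $s$, so that $U_0(-s)\mcal{A}(s)U_0(s)$ is constant on each side of $[0,t]$. Let $\psi^\pm_s=\One_{[0,t]}(s)e^{\pm\eta s}\psi_s$, and note that $\|\psi^\pm\|_{\mcal{H}}^2\lesssim T$. For an operator $\mcal{Y}$ on $\mcal{H}$ define
\begin{equation}\label{eq:I}
I[\mcal{Y}]=\jb{\psi^+,\chi S[\mcal{A}\mcal{Y}]\chi\psi^-}_{\mcal{H}}-\jb{\mcal{A}\psi^+,\chi S[\mcal{Y}]\chi\psi^-}_{\mcal{H}} .
\end{equation}
We call the two terms the gain and the loss.

\begin{lemma}\label{lem:identity}
We have
\[
\Expec F(W)-\jb{\psi,A_t\psi}=\Expec\Big[2\eps^2\Impt I[\mcal{G}]-\int_0^t\jb{\psi_s,\dot A_{t-s}\psi_s}\diff s\Big].
\]
\end{lemma}
\begin{proof}
The left side is the expected integral over $[0,t]$ of
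\[
\partial_s\jb{\psi_s,A_{t-s}\psi_s}=\jb{\psi_s,i\eps[W,A_{t-s}]\psi_s}-\jb{\psi_s,\dot A_{t-s}\psi_s}.
\]
The derivative of $\psi_s$ in the direction $W'$ is $-i\eps\int_0^sU(u)W'\psi_{s-u}\diff u$. Since $i[W',A_{t-s}]$ is self-adjoint, Gaussian integration by parts gives
\[
\Expec\jb{\psi_s,i\eps[W,A_{t-s}]\psi_s}=2\eps^2\Rept\Expec\mathbf{E}'\int_0^s\jb{\psi_s,[W',A_{t-s}]U(u)W'\psi_{s-u}}\diff u .
\]
Integrate in $s$ and use~\eqref{eq:retarded}. The weights in $\psi^\pm$ cancel the factor $e^{-\eta u}$.
\end{proof}

\subsection{Applying the local law}
\begin{proposition}\label{prp:memory}
With overwhelming probability, $|I[\mcal{G}]-I[\mcal{G}_\tau]|\lesssim T/N$.
\end{proposition}
\begin{proof}
Let $\mcal{X}=\mcal{G}-\mcal{G}_\tau$, which is the multiplier $X(E)$. We work on the good event and on the event of Corollary~\ref{cor:law}. Then $\mcal{X}=\mcal{D}\mcal{M}\mcal{D}$ with $\|\mcal{M}\|\lesssim N^2$.

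\emph{Step 1: large momenta.} The operator $\mcal{P}=H_0-i\partial_s-i\eta_0$ satisfies $|\mcal{P}|=\mcal{D}^{-2}\geq\eta_0$. The commutator $[\mcal{P},\mcal{A}]=i\One_{[0,t]}(s)\dot A_{t-s}$ has norm $O(\eps^2)$, so $\|\mcal{D}^{-2}\mcal{A}\mcal{D}^2\|\lesssim1$. Complex interpolation with $\|\mcal{A}\|\lesssim1$ gives $\|\mcal{D}^{-1}\mcal{A}\mcal{D}\|\lesssim1$. Now write
\[
\mcal{X}-\Pi\mcal{X}\Pi=(1-\Pi)\mcal{X}+\Pi\mcal{X}(1-\Pi),
\]
and recall that $\mcal{A}$ changes momenta by at most $2\eps$. Each of these two terms, with or without a factor $\mcal{A}$ on its left, has the form $\mcal{D}\mcal{M}'\mcal{D}$ with $\|\mcal{M}'\|\lesssim N^2$, and carries a factor $\One_{|p|\geq P/2}$ on one side. By Lemma~\ref{lem:S} and~\eqref{eq:Dloc},
\[
|I[\mcal{X}-\Pi\mcal{X}\Pi]|\lesssim TN^2P^{-\nu}|\log\eps|\lesssim T/N .
\]
It remains to bound $I[\Pi\mcal{X}\Pi]$. In the next two steps we use the Schur test in $(x,y)$ together with
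\[
\int_{|v|\leq4L}|R(v)|\jb{v}\diff v\lesssim|\log\eps| .
\]

\emph{Step 2: the gain term.} Fix $x$ and $y$. Let $h_{xy}(r,\cdot)$ be the result of applying the scalar multiplier $(A_r\Pi X(E)\Pi)(x,y)$ to the function $s\mapsto\psi^-_s(y)$. The gain term equals
\[
\iint\chi(x)\chi(y)R(x-y)\int_0^t\overline{\psi^+_s(x)}\,h_{xy}(t-s,s)\diff s\diff x\diff y .
\]
To separate the two occurrences of $s$, we use
\[
|h_{xy}(t-s,s)|^2\leq|h_{xy}(0,s)|^2+2\int_0^t|h_{xy}(r,s)|\,|\partial_rh_{xy}(r,s)|\diff r .
\]
Integrate in $s$, and for each fixed $r$ apply Cauchy--Schwarz, Plancherel and~\eqref{eq:lawgain}. This gives
\[
\int_0^t|h_{xy}(t-s,s)|^2\diff s\lessapprox\mu^2(1+\eps^{3/2}T)\jb{x-y}^2\int|\psi^-_s(y)|^2\diff s .
\]
By~\eqref{eq:params}, $\mu^2\eps^{3/2}T=\eps\mu^{-3}\lessapprox\eps^{1/10}$. Hence the gain term is $\lessapprox(\mu+\eps^{1/20})T$.

\emph{Step 3: the loss term.} Let $\phi=\mcal{A}\psi^+$. By Plancherel and~\eqref{eq:lawloss}, the loss term is
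\[
\lessapprox\mu T+T^{1/2}\Big(\int_{|E|<E_0}\|\widetilde\phi(E)\|^2\diff E\Big)^{1/2}.
\]
On $(0,t)$ the vector $(\partial_s+iH_0)\phi_s=e^{\eta s}(\eta A_{t-s}-\dot A_{t-s}-i\eps A_{t-s}W)\psi_s$ has norm $\lessapprox\eps$, and
\[
i(H_0-E)\widetilde\phi(E)=\phi_0-e^{itE}\phi_t+\int_0^te^{isE}(\partial_s+iH_0)\phi_s\diff s .
\]
By Lemma~\ref{lem:A}(iv) and self-adjointness, the range of $A_r$ lies in $\{H_0\geq2E_0\}$. For $|E|<E_0$ we may therefore divide by $H_0-E\geq E_0$. Plancherel then gives
\[
\int_{|E|<E_0}\|\widetilde\phi(E)\|^2\diff E\lessapprox1+\eps^2T\lessapprox1 .
\]
Since $T\geq\eps^{-1/2}$, the loss term is $\lessapprox(\mu+\eps^{1/4})T$.

Both terms are $\lessapprox\eps^{\gamma/10}T$, and hence $O(T/N)$.
\end{proof}

\section{Recovering the collision operator}\label{sec:markov}
The computation in this section is deterministic.

\begin{proposition}\label{prp:markov}
If $\|W\|_\infty\leq N$ and $\psi$ is supported in $B_L$, then
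\[
\Big|2\Impt I[\mcal{G}_\tau]-\int_0^t\jb{\psi_s,\Op(\mcal{Q}a_{t-s})\psi_s}\diff s\Big|\lesssim T/N+\eps^8\|\psi\|_{H^1}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: removing $\chi$.} Conservation of energy gives
\begin{equation}\label{eq:energy}
\|\psi_s\|_{H^1}^2\leq\|\psi\|_{H^1}^2+4\eps\|W\|_\infty\|\psi\|^2 .
\end{equation}
The function $(1-\chi)\psi_s$ vanishes initially and solves the Schr\"odinger equation with source $[H_0,\chi]\psi_s$. So its norm is $\lesssim TL^{-1}\|\psi\|_{H^1}\leq\eps^{12}\|\psi\|_{H^1}$. Writing $\chi$ as a Fourier integral, Lemma~\ref{lem:A}(ii) gives $\|[\chi,A_r]\|\lesssim\eps^{14}$. Since $\|\mcal{G}_\tau\|\leq\tau$ and $T\tau\leq\eps^{-4}$, deleting every $\chi$ in~\eqref{eq:I} changes $I[\mcal{G}_\tau]$ by $O(\eps^8\|\psi\|_{H^1})$.

By~\eqref{eq:boost} and~\eqref{eq:retarded}, what remains is $i\int_0^t\jb{\psi_s,J_s}\diff s$, where
\[
J_s=\int_0^s\!\!\int\rho(q)\Op(b^q)\,e^{-u/\tau-iu\,\omega(-i\nabla-q)}\psi_{s-u}\diff q\diff u
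\]
and $b^q(x,p)=b_{t-s}(x,p-q)-b_{t-s}(x,p)$.

\emph{Step 2: integrating by parts in $u$.} Define
\[
m_q(k)=\frac1{\tau^{-1}+i(\omega(k-q)-\omega(k))},\qquad\Gamma(u)=\int\rho(q)\Op(b^q)\,\big(m_qe^{-u/m_q}\big)(-i\nabla)\diff q .
\]
The vector $\xi_u=U_0(u)\psi_{s-u}$ satisfies $\|\partial_u\xi_u\|\leq\eps N$, and
\begin{equation}\label{eq:J}
J_s=-\int_0^s\Gamma'(u)\xi_u\diff u=\Gamma(0)\psi_s-\Gamma(s)\xi_s+\int_0^s\Gamma(u)\partial_u\xi_u\diff u .
\end{equation}
If $|k-p|\leq\eps$, then
\[
|m_q(k)-m_q(p)|=|m_q(k)m_q(p)|\,|q\cdot(k-p)|\leq\eps\tau|q|\,|m_q(p)| .
\]
Also $\int\jb{q}\rho(q)|m_q(p)|\diff q\lesssim|\log\eps|$ uniformly in $p$, by~\eqref{eq:rho} and~\eqref{eq:shell}. Write $\Op(b^q)=\mcal{T}^*b^q\mcal{T}$. For each fixed $p$, apply Minkowski's inequality in $q$ and then~\eqref{eq:Tmult}, first with the multiplier $m_qe^{-u/m_q}$ and then with $m_q-m_q(p)$. We obtain
\[
\|\Gamma(u)\|\lessapprox e^{-u/\tau},\qquad\|\Gamma(0)-\Op(\beta)\|\lessapprox\eps\tau,\qquad\beta(x,p):=\int\rho(q)b^q(x,p)m_q(p)\diff q .
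\]
So~\eqref{eq:J} gives $\|J_s-\Op(\beta)\psi_s\|\lessapprox e^{-s/\tau}+\eps\tau$.

\emph{Step 3: passing to the energy shell.} We have $2\Rept\jb{\psi_s,\Op(\beta)\psi_s}=\jb{\psi_s,\Op(2\Rept\beta)\psi_s}$. Let $a=a_{t-s}$. By Lemma~\ref{lem:A}(i), replacing $b_{t-s}$ by $a$ changes $\beta$ uniformly by $\lessapprox\eps^{1/2}$. After this replacement, $2\Rept\beta(x,p)$ is the Poisson integral
\[
\int\frac{2\tau^{-1}h(E)\diff E}{\tau^{-2}+(E-\omega(p))^2},\qquad h(E)=\int\delta(\omega(p')-E)\rho(p-p')[a(x,p')-a(x,p)]\diff p',
\]
whereas $\mcal{Q}a(x,p)=2\pi h(\omega(p))$. We claim that
\begin{equation}\label{eq:holder}
|h(E)-h(\omega(p))|\lessapprox\eps^{-1/4}|E-\omega(p)|^{1/2}.
\end{equation}
Since $h$ is bounded by~\eqref{eq:shell}, we may assume that $|E-\omega(p)|\leq\eps^{1/2}$. If $|p|\leq1/(2N)$, both terms vanish. Otherwise $\lambda=\sqrt{2E}$ satisfies $|\lambda-|p||\lessapprox|E-\omega(p)|$, and
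\[
h(E)=\lambda^{d-2}\int_{\mathbf{S}^{d-1}}\rho(p-\lambda v)[a(x,\lambda v)-a(x,p)]\diff v .
\]
Replace $\lambda$ by $|p|$ in each of the three factors in turn. The bounds~\eqref{eq:rho}, \eqref{eq:shell} and $\|\nabla_pa\|_\infty\lessapprox\eps^{-1/2}$ (Lemma~\ref{lem:reg}) give~\eqref{eq:holder}. It follows that
\[
\|2\Rept\beta-\mcal{Q}a\|_\infty\lessapprox\eps^{1/2}+\eps^{-1/4}\tau^{-1/2}\lessapprox\mu^{1/2}.
\]

After integration in $s$, the errors from Steps 2 and 3 are $\lessapprox\tau+T(\eps\tau+\mu^{1/2})$. By~\eqref{eq:params} this is $\lessapprox\eps^{\gamma/10}T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:gauss}]
Insert Propositions~\ref{prp:memory} and~\ref{prp:markov} into Lemma~\ref{lem:identity}, and use Lemma~\ref{lem:A}(iii). The terms containing $\Op(\mcal{Q}a_{t-s})$ cancel. On the exceptional event we use the deterministic bound $|I[\mcal{G}]|\lesssim T/\eta$.
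\end{proof}

\section{Removing the cutoff on the potential}\label{sec:cutoff}
We now return to the stationary Hamiltonian $H$. A very fast particle hardly feels the potential, and a slower one travels much less than $L$ in time $t$. We treat these two cases in turn.

\subsection{The first Born approximation}
\begin{lemma}\label{lem:born}
Let $\phi$ be a deterministic unit vector. Then $e^{-ihH}\phi=U_0(h)\phi+\phi_1+\phi_2$, where
\begin{equation}\label{eq:born}
\Expec|\widehat{\phi_1}(p')|^2=\eps^2\int\rho(p-p')\Big|\int_0^he^{is(\omega(p')-\omega(p))}\diff s\Big|^2|\widehat\phi(p)|^2\diff p
\end{equation}
and $\Expec\|\phi_2\|^2\lesssim(\eps h)^4$. If $\widehat\phi$ is supported in $\{|p|\geq\eps^{-5}/2\}$, then
\begin{equation}\label{eq:fast}
\Expec\|e^{\mp itH}\phi-U_0(\pm t)\phi\|\lesssim\eps^3T .
\end{equation}
\end{lemma}
\begin{proof}
By density we may take $\phi$ to be a Schwartz function. The linear growth of $V$ and $\nabla V$ then allows us to apply Duhamel's formula twice. This gives $\phi_1=-i\eps\int_0^hU_0(h-s)VU_0(s)\phi\diff s$, and hence~\eqref{eq:born}. It also reduces the bound on $\phi_2$ to
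\[
\sup_u\|\Expec VU_0(-u)V^2U_0(u)V\|\lesssim1 .
\]
To prove this, write $\Expec\prod_{j=1}^4V(x_j)$ as a sum of three products of covariances and a fourth cumulant. The cumulant vanishes in case (b). In case (a) it is a compactly supported $C^{20d}$ function of the differences $x_j-x_1$. So the four-point function is the Fourier transform of a measure of bounded total variation, and the operator in question is an integral of unitary operators against that measure.

If $\widehat\phi$ is supported in $\{|p|\geq\eps^{-5}/2\}$, then~\eqref{eq:born}, \eqref{eq:shell} and Plancherel in $s$ give $\Expec\|\phi_1\|^2\lesssim\eps^7|h|$. Thus $\Expec\|(e^{-ihH}-U_0(h))\phi\|\lesssim\eps^4$ for $|h|\leq\eps$. Divide the time interval into $O(T/\eps)$ such steps and telescope, applying this bound to the deterministic vectors $U_0(jh)\phi$. This proves~\eqref{eq:fast}.
\end{proof}

\subsection{The proof of Proposition~\ref{prp:cutoff}}
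Let $Y=\Evol_t[A_0]-A_t$. Since $Y$ is self-adjoint, it suffices to bound $\|Y\One_{|p|\geq\eps^{-5}}\|$, and to bound $\jb{\psi,Y\psi}$ for unit vectors with $\|\psi\|_{H^1}\lesssim\eps^{-5}$.

\emph{Fast particles.} Let $\phi$ be a unit vector with momenta $|p|\geq\eps^{-5}$. Apply~\eqref{eq:fast} to $\phi$ and to $A_0U_0(t)\phi$. This shows that $\Evol_t[A_0]\phi=U_0(-t)A_0U_0(t)\phi+O(\eps^3T)$. On the other hand,
\[
A_t-U_0(-t)A_0U_0(t)=\int_0^tU_0(r-t)\dot A_rU_0(t-r)\diff r .
\]
By~\eqref{eq:shell} we have $|\mcal{Q}a_r|\lesssim\jb{p}^{-1}$. So by Lemma~\ref{lem:A}(iii) and~\eqref{eq:Tmult}, the right side applied to $\phi$ has norm $\lessapprox\eps^{5/2}T$. Hence $\|Y\phi\|\lesssim\eps^2T/N$.

\emph{Slow particles.} By density we may assume that $\psi\in C_c^\infty$. Fix a real $\zeta\in C_c^\infty(B_1)$ with $\|\zeta\|=1$. Let $\zeta_y(x)=L^{-d/2}\zeta((x-y)/L)$, so that $\int\zeta_y^2\diff y=1$. Let $U^y$ be the propagator with potential $\chi(\cdot-y)V$, and set
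\[
\Phi_s=\int\zeta_yU^y(s)\zeta_y\psi\diff y .
\]
Then $\Phi_0=\psi$ and $(i\partial_s-H)\Phi_s=-\int[H_0,\zeta_y]U^y(s)\zeta_y\psi\diff y$. By Cauchy--Schwarz in $y$ at each point $x$, and then by~\eqref{eq:energy},
\[
\Expec\|(i\partial_s-H)\Phi_s\|^2\lesssim L^{-2}\int\Expec\|U^y(s)\zeta_y\psi\|_{H^1}^2\diff y\lesssim L^{-2}\|\psi\|_{H^1}^2\lesssim\eps^{20}.
\]
Thus $\Expec\|e^{-itH}\psi-\Phi_t\|\lesssim\eps^7$, and
\[
\Expec\int\|\zeta_ye^{-itH}\psi-U^y(t)\zeta_y\psi\|^2\diff y=2-2\Rept\Expec\jb{e^{-itH}\psi,\Phi_t}\lesssim\eps^7 .
\]
Moreover, by Lemma~\ref{lem:A}(ii),
\[
\int\zeta_yA_r\zeta_y\diff y=\int|\widehat\zeta(q)|^2e^{iq\cdot x/L}A_re^{-iq\cdot x/L}\diff q=A_r+O(\eps^{14}).
\]
Combining the last two estimates, we find that
\[
\jb{\psi,Y\psi}=\int\Big[\Expec\jb{U^y(t)\zeta_y\psi,A_0U^y(t)\zeta_y\psi}-\jb{\zeta_y\psi,A_t\zeta_y\psi}\Big]\diff y+O(\eps^{7/2}).
\]
The law of $V$ is invariant under translations, and the construction of $A_r$ commutes with them. So~\eqref{eq:local} bounds the integrand by a constant times
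\[
\eps^2TN^{-1}\|\zeta_y\psi\|^2+\eps^{10}\|\zeta_y\psi\|\,\|\zeta_y\psi\|_{H^1}.
\]
Its integral is $O(\eps^2T/N+\eps^5)$, which completes the proof. \qed

\subsection{The threshold for short times}\label{sec:sharp}
Here we check that the maximum in~\eqref{eq:main} is needed. Take an admissible potential with $\rho(0)>0$, and let $t=\eps^{-1/2}$. Let $a_0(p)=f((\omega(p)-1)/\sqrt\eps)$, where $0\leq f\leq1$ is smooth, supported in $[-1,1]$, and equal to $1$ near $0$. Then $\|a_0\|_*\lesssim1$, and $a_t=a_0$ because $a_0$ depends only on $|p|$.

Let $\phi$ be a unit vector with $\widehat\phi$ supported in $\{a_0=1\}$, and let $\Pi'$ be the projection onto $\{|H_0-1|>\sqrt\eps\}$. By Lemma~\ref{lem:born},
\begin{align*}
\jb{\phi,(\Op^w(a_t)-\Evol_t[\Op^w(a_0)])\phi}&\geq\Expec\|\Pi'e^{-itH}\phi\|^2\geq\tfrac12\Expec\|\Pi'\phi_1\|^2-\Expec\|\phi_2\|^2\\
&\geq c\eps^2\int_{2\sqrt\eps}^{3\sqrt\eps}\frac{\sin^2(tu/2)}{u^2}\diff u-C\eps^2\geq c'\eps^2t
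\end{align*}
for small $\eps$. No bound of the form $C\eps^{2+\kappa}t$ with $\kappa>0$ can hold at this time.

\appendix

\section{Regularity for the linear Boltzmann equation}\label{sec:reg}
\begin{lemma}\label{lem:reg}
For $r\geq0$, the function $a_r$ is supported in $\{|p|\geq1/N\}$ and satisfies $\|a_r\|_\infty\leq1$ and
\[
\|a_r\|_*+\|\mcal{Q}a_r\|_*\lesssim(1+\eps^2r)^{2d+1}.
\]
In particular both norms are $\lessapprox1$ for $r\leq t$.
\end{lemma}
\begin{proof}
Equation~\eqref{eq:boltz} is the backward equation of a Markov process which preserves $|p|$ and has bounded jump rate. So for each $\lambda$ its evolution is a contraction in the supremum norm on $\{|p|=\lambda\}$. This proves the first two claims.

Let $Z$ denote any of the vector fields $p\cdot\nabla_p$ and $p_i\partial_{p_j}-p_j\partial_{p_i}$, and let $Z^k$ denote any product of $k$ of them. Write $\mcal{Q}_\sigma$ for the collision operator with $\sigma$ in place of $\rho$. If $g$ is a rotation times a scalar $s>0$, a change of variables gives $(\mcal{Q}_\sigma a)\circ g=s^{d-2}\mcal{Q}_{\sigma\circ g}(a\circ g)$. Differentiating in $g$, we find
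\begin{equation}\label{eq:comm}
[Z,\mcal{Q}_\sigma]=\mcal{Q}_{Z\sigma+c\sigma},\quad c\in\{0,d-2\}.
\end{equation}
Also $[Z,p\cdot\nabla_x]=(Zp)\cdot\nabla_x$, whose coefficients are again linear in $p$. For $k\leq2d+1$, the function $Z^k\rho$ is the Fourier transform of a combination of terms $x^\alpha\partial^\beta R$ with $|\alpha|=|\beta|\leq k$. These have $4d$ integrable derivatives, so $|Z^k\rho|\lesssim\jb{q}^{-4d}$. By~\eqref{eq:shell}, every $\mcal{Q}_{Z^k\rho}$ is bounded in the supremum norm on each set $\{|p|=\lambda\}$, uniformly in $\lambda$. In particular the Duhamel series around free transport converges in $C^{2d+1}$ for bounded $|p|$, and we may differentiate the equation.

Fix $\lambda\geq1/N\geq\eps^{1/2}$, and for $k\leq2d+1$ set
\[
n_k(a)=\max_{|\alpha|\leq2d+1-k}\ \max_{Z^k}\ \eps^{-3|\alpha|/2}(\eps^{1/2}/\lambda)^k\sup_{x,\,|p|=\lambda}|\partial_x^\alpha Z^ka| .
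\]
Since $|p|^2\partial_{p_i}=p_i\,p\cdot\nabla_p+\sum_jp_j(p_j\partial_{p_i}-p_i\partial_{p_j})$ and $\lambda\geq\eps^{1/2}$, the quantity $\sup_\lambda\max_kn_k(a)$ is comparable to $\|a\|_*$. The function $\partial_x^\alpha Z^ka_r$ solves~\eqref{eq:boltz} with a source made of commutator terms. Each such term contains fewer than $k$ fields $Z$. It carries either a factor $\eps^2$, or a factor $O(\lambda)$ and one more $x$ derivative. In the latter case its weight is at most $\lambda\cdot\eps^{3/2}\cdot\eps^{1/2}/\lambda=\eps^2$. The contraction property therefore gives
\[
n_k(a_r)\leq n_k(a_0)+C\eps^2\sum_{j<k}\int_0^rn_j(a_s)\diff s .
\]
By induction on $k$, $n_k(a_r)\lesssim(1+\eps^2r)^k$. Finally, \eqref{eq:comm} gives $n_k(\mcal{Q}a)\lesssim\max_{j\leq k}n_j(a)$.
\end{proof}

\section{Construction of the test operators}\label{sec:quant}
\begin{proof}[Proof of Lemma~\ref{lem:A}]
Let $w(x,p)=w_0(\eps x,p/\eps)$, where
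\[
w_0(x,p)=(2\pi)^{-d}\int\varphi(x+y/2)\varphi(x-y/2)e^{-ip\cdot y}\diff y
\]
is the Wigner function of $\varphi$. It is a real, even Schwartz function of integral $1$, supported in $\{|p|\leq1\}$. The projection onto $\varphi_{x,p}$ has as its Weyl symbol a translate of $(2\pi)^dw$, so $\Op(b)=\Op^w(w*b)$. We define
\[
b_r=2a_r-w*a_r,\qquad\text{so that}\qquad A_r=\Op^w(v*a_r),\quad v=2w-w*w .
\]
Let $\bar\partial$ denote derivatives in the variables $(\eps x,p/\eps)$. By Lemma~\ref{lem:reg},
\begin{equation}\label{eq:micro}
\|\bar\partial^\alpha a_r\|_\infty+\|\bar\partial^\alpha\mcal{Q}a_r\|_\infty\lessapprox\eps^{|\alpha|/2},\qquad|\alpha|\leq2d+1 .
\end{equation}

(i) The bounds on $b_r$ follow from $\|a_r\|_\infty\leq1$ and~\eqref{eq:micro}. Since $\delta-v=(\delta-w)*(\delta-w)$ and $w$ is even, $v$ has integral $1$ and vanishing moments of orders $1$, $2$ and $3$. Hence $\|\bar\partial^\alpha(a_r-v*a_r)\|_\infty\lessapprox\eps^2$ for $|\alpha|\leq2d+1$. For $|\alpha|\geq4$ this is immediate from~\eqref{eq:micro}, and for $|\alpha|<4$ it follows from Taylor's formula with a remainder of order $4-|\alpha|$. Now apply the Calder\'on--Vaillancourt inequality.

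(ii) This follows from~\eqref{eq:boost} and $\|\nabla_pb_r\|_\infty\lessapprox\eps^{-1/2}$.

(iii) The identity $i[H_0,\Op^w(a)]=\Op^w(p\cdot\nabla_xa)$ is exact. So $\dot A_r$ has Weyl symbol
\[
\eps^2v*\mcal{Q}a_r-\sum_j(p_jv)*\partial_{x_j}a_r .
\]
Placing all the derivatives $\bar\partial$ on $p_jv$, we see that the sum quantizes to an operator of norm $\lesssim\eps\|\nabla_xa_r\|_\infty\lessapprox\eps^{5/2}$. The first term quantizes to $\eps^2\Op(2\mcal{Q}a_r-w*\mcal{Q}a_r)$. By~\eqref{eq:micro} this differs from $\eps^2\Op(\mcal{Q}a_r)$ by $\lessapprox\eps^{5/2}$. Since $\|\mcal{Q}a_r\|_\infty\lesssim1$, we also get $\|\dot A_r\|\lesssim\eps^2$.

(iv) Applying $\Op(b_r)$ to $e^{ik\cdot x}$ shows that $c_r=w_1*b_r$, where
\[
w_1(x,k)=(2\pi)^{-d/2}\varphi(\eps x)\,\widehat\varphi(k/\eps)\,e^{-ik\cdot x}.
\]
This kernel has $L^1$ norm $O(1)$ and is supported in $\{|k|\leq\eps\}$. So $c_r$ vanishes for $|k|<1/N-2\eps$, and in particular for $\omega(k)\leq2E_0$. The remaining bounds hold for $a_r$, by~\eqref{eq:micro} and the equation $\partial_ra_r=p\cdot\nabla_xa_r+\eps^2\mcal{Q}a_r$. They are preserved by convolution with $w$ and with $w_1$.
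\end{proof}

\end{document}
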